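\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{pr}[subsubsection]{Proposition}
\newtheorem{lm}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\bA}{\mathbb A}\nc{\bC}{\mathbb C}\nc{\bD}{\mathbb D}\nc{\bG}{\mathbb G}
\nc{\bL}{\mathbb L}\nc{\bR}{\mathbb R}
\nc{\cA}{\mathcal A}\nc{\cE}{\mathcal E}\nc{\cF}{\mathcal F}\nc{\cG}{\mathcal G}
\nc{\cH}{\mathcal H}\nc{\cK}{\mathcal K}\nc{\cM}{\mathcal M}\nc{\cQ}{\mathcal Q}
\nc{\cS}{\mathcal S}\nc{\cT}{\mathcal T}\nc{\cW}{\mathcal W}\nc{\cZ}{\mathcal Z}
\nc{\Bun}{\on{Bun}}\nc{\Nilp}{\on{Nilp}}\nc{\Shv}{\on{Shv}}\nc{\Rep}{\on{Rep}}
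\nc{\Whit}{\on{Whit}}\nc{\Ran}{\on{Ran}}\nc{\Hom}{\on{Hom}}\nc{\Vect}{\on{Vect}}
\nc{\coeff}{\on{coeff}}\nc{\Spr}{\on{Spr}}\nc{\Div}{\on{Div}}\nc{\hyp}{\on{hyp}}
\nc{\fus}{\on{fus}}\nc{\res}{\on{res}}\nc{\SSup}{\on{SS}}
\nc{\reg}{\mathrm{reg}}\nc{\msh}{\mu\mathrm{sh}}\nc{\mhom}{\mu\mathrm{hom}}
\nc{\sHom}{\mathcal{H}om}\nc{\ux}{{\underline x}}\nc{\uy}{{\underline y}}
\nc{\sfp}{\mathsf p}

\begin{document}

\title{The quantum Betti Langlands functor is a microlocal equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bogdanova constructed a functor from twisted sheaves on $\Bun_G$ with nilpotent singular support to the factorization homology of $\Rep_q(\check G)$. We prove that it is microlocal restriction to the generically regular part of the nilpotent cone, followed by an equivalence. This holds for every adjoint group, every curve and every level, including all roots of unity. As in the construction of the functor, the quantum group enters through the fundamental local equivalence. The corresponding statement for Whittaker categories is unconditional.
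\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

This paper is about the functor
$$\bL_\kappa:\Shv_{\kappa,\Nilp}(\Bun_G)\to\int_X\Rep_q(\check G)$$
constructed in \cite{B1}. We show that it factors as
$$\Shv_{\kappa,\Nilp}(\Bun_G)\xrightarrow{\res}\msh_\kappa(\Nilp^{\reg})\xrightarrow{\ \cong\ }\int_X\Rep_q(\check G).$$
The middle term is the category of twisted microsheaves on the open part of the global nilpotent cone where the Higgs field is generically regular, and $\res$ is restriction. There is no condition on the level, the genus or the Dynkin type.

\subsection{Quantum Langlands duality and the nilpotent cone.}

Let $X$ be a smooth connected projective complex curve and $G$ a group of adjoint type. Ben-Zvi and Nadler \cite{BZN} predicted that the source and the target of $\bL_\kappa$ are equivalent. In \cite{B1} the prediction takes the following form.

\begin{conj}\label{conj}
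The functor $\bL_\kappa$ is an equivalence.
\end{conj}

For $q=1$ the target has to be enlarged, and the corrected statement is the main theorem of \cite{GLC}. The de Rham form of the quantum conjecture was recently established at irrational levels in the preprint \cite{OAI}. On the Betti side, what is available for general $q$ is the existence of the functor \cite[Theorem 6.3.1]{B1}; see also \cite{Pa} for the spectral action in the metaplectic case. Our proofs use neither \cite{GLC} nor \cite{OAI}.

\subsubsection{Whittaker coefficients and singular support.}
F{\ae}rgeman and Raskin \cite{FR} found that Whittaker coefficients detect generically regular singular support, and Nadler and Taylor \cite{NT} proved that the first coefficient is a microstalk. In the twisted setting, Bogdanova \cite{B2} showed that the coefficient at a divisor is a microstalk when the singular support contains no component of smaller degree. Taylor \cite{Ta} extended the result of \cite{FR} to integer coefficients, using the contraction of $\Nilp^{\reg}$ onto spaces of divisors. These works compare individual functionals and their kernels. We compare the categories.

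\subsection{Main result.}

For an open subset $U\subset X$ in the analytic topology, let $\Nilp_U\subset\Nilp^{\reg}$ be the open substack of Higgs fields which are regular at every point of $X\setminus U$. In particular $\Nilp_X=\Nilp^{\reg}$.

The construction of $\bL_\kappa$ in \cite{B1} assumes the fundamental local equivalence (FLE) over the Ran space, which is Conjecture 3 of that paper. We recall it in \S\ref{fle}.

\begin{thm}\label{main}
Assume the FLE. For every level $\kappa$ and every nonempty connected open $U\subset X$, Whittaker coefficients define an equivalence
$$\bL^\mu_\kappa:\msh_\kappa(\Nilp_U)\xrightarrow{\ \cong\ }\int_U\Rep_q(\check G).$$
For $U=X$ we have $\bL_\kappa\cong\bL^\mu_\kappa\circ\res$.
\end{thm}

If one does not insist on naming the quantum group, no hypothesis is needed.

\begin{thm}\label{uncond}
For every level $\kappa$, the Whittaker categories $\Whit_{\kappa,\ux}$, $\ux\in\Ran(X)$, are the costalks of a constructible cosheaf of DG categories whose specialization functors are nearby cycles. Its category of sections over $\Ran(U)$, for $U$ nonempty and connected, is $\msh_\kappa(\Nilp_U)$. The resulting projections $\msh_\kappa(\Nilp^{\reg})\to\Whit_{\kappa,\ux}$, composed with $\res$, are the Whittaker coefficient functors.
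\end{thm}

The following is immediate from Theorem \ref{main}.

\begin{cor}\label{cor}
Assume the FLE, and let $\cF,\cG\in\Shv_{\kappa,\Nilp}(\Bun_G)$.
\begin{enumerate}[(1)]
\item $\bL_\kappa(\cF)=0$ if and only if $\SSup(\cF)$ does not meet $\Nilp^{\reg}$.
\item $\Hom(\bL_\kappa\cF,\bL_\kappa\cG)\cong\Gamma(\Nilp^{\reg},\mhom(\cF,\cG))$.
\item Conjecture \ref{conj} holds at level $\kappa$ if and only if $\res$ is an equivalence.
\end{enumerate}
\end{cor}

\begin{rem}
We do not prove Conjecture \ref{conj}. By part (3), what remains is an extension problem for microsheaves across the irregular locus, in which the dual group does not appear. That problem depends on the level: for $q=1$ the functor $\res$ kills the constant sheaf.
\end{rem}

\subsection{Outline of the proof.}

A generically regular Higgs field fails to be regular at finitely many points. So the opens $\Nilp_U$, with $U$ a union of disks, cover $\Nilp^{\reg}$, and descent for this cover has the shape of factorization homology. The main task is to show that for small disks around $\ux$ one gets $\Whit_{\kappa,\ux}$.

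Both categories are assembled from copies of $\Vect$, one for each dominant divisor $D$ supported on $\ux$. On the microlocal side, $D$ labels a stratum which contracts to a hyperbolic fixed point of the scaling action. At such a point we define two Morse groups $m^+$ and $m^-$. The key formula (Proposition \ref{key}) says that the morphisms $\cF\to\cG$ supported on the stratum are computed by $\Hom(m^+\cF,m^-\cG)$.

We use this formula twice. In Section \ref{attach} it shows that attaching a stratum is a recollement. In Section \ref{coeffs} we apply it with a Whittaker sheaf in place of $\cF$. This shows that Whittaker coefficients of microsheaves are compatible with collisions of points, and that they match the two recollements.

Recollements coming from a scaling action appear in \cite{Na} for Fukaya categories and in \cite{BDMN} for deformation quantizations. Our formula is a microlocal relative of hyperbolic localization \cite{Br}. We also use Tamarkin's translation argument \cite{Tam}, and the doubling construction of Guillermou \cite{Gu}, Nadler--Shende \cite{NS} and Kuo--Li \cite{KL}.

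\subsection{Notations and conventions.}

\subsubsection{Lie theory.}
As in \cite{B1}, $G$ is adjoint. We fix opposite Borel subgroups $B=TN$ and $B^-=TN^-$. Write $\check\Lambda^+$ for the dominant coweights, ordered by positive coroots. For a finite set $\ux\subset X$, let $\Div^+_\ux$ be the poset of $\check\Lambda^+$-valued divisors supported on $\ux$. An \emph{ideal} in either poset is a finite subset closed under going down.

\subsubsection{Sheaves.}
Sheaves are complexes of vector spaces over the coefficient field $k$ in the analytic topology; see \cite{RS} for the use of \cite{KS} with unbounded complexes. Constructibility is meant in the subanalytic sense. \emph{Weakly} constructible sheaves may have infinite-dimensional stalks. Sheaves on stacks over $\Bun_G$ are twisted by the gerbe attached to $\kappa$. We trivialize it in local arguments and usually drop it from the notation. The sign $\approx$ means a functorial isomorphism up to a shift which does not depend on the sheaves involved.

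For a real function $f$ put $\Phi_f\cH=(\Gamma_{\{f\ge0\}}\cH)|_{f=0}$. On weakly constructible sheaves, Verdier duality $\bD$ exchanges $*$- and $!$-restrictions, and $\bD\Phi_f\cong\Phi_{-f}\bD$.

\section{Generalities.}

\subsection{Microsheaves.}

For a real analytic manifold $Y$, let $\msh$ be the conic sheaf of categories on $T^*Y$ associated with $\Omega\mapsto\Shv(Y)/\Shv_{T^*Y\setminus\Omega}(Y)$. Its sheaves of morphisms are $\mhom$. For a subanalytic conic Lagrangian $L$, the objects supported on $L$ form a sheaf of presentable categories $\msh_L$ on $L$. We use the following facts from \cite[Chapters V--VII]{KS} and \cite{NS}.

\begin{enumerate}[(M1)]
\item Locally, $\msh_L$ is invariant under contact transformations. If $L'$ is the pullback of $L$ along a submersion, then $\msh_{L'}$ is the inverse image of $\msh_L$.
\item If $L$ is smooth, $\msh_L$ is locally constant with stalk $\Vect$. An identification of the stalk is given by the stalk of $\Phi_f$, for any $f$ such that the graph of $df$ is transverse to $L$.
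\item Every germ of $\msh_L$ has a weakly constructible representative. (Put $L$ in generic position, apply the microlocal cut-off, and transform back by a constructible kernel.)
\item Let $\Lambda$ be a subanalytic Legendrian, closed in an open subset $\Omega$ of a cosphere bundle, and let $Z\subset\Lambda$ be compact. Every object of $\msh_\Lambda(\Lambda)$ agrees, on a neighborhood of $Z$ in $\Omega$, with the microlocalization of a sheaf.
\end{enumerate}

The last fact is the doubling theorem (\cite[\S7]{NS}, \cite[\S4]{KL}, \cite[Theorem 5.2.1]{LNS}), applied to a relatively compact subanalytic open $\Lambda'\subset\Lambda$ containing $Z$. It produces a sheaf microsupported on the closure of the union of $\Lambda'$ and a disjoint push-off of $\Lambda'$, with prescribed microlocalization on $\Lambda'$.

By (M1) the definition extends to smooth stacks, by descent from smooth charts. For a conic open $\Omega\subset\Nilp$ we write $\msh_\kappa(\Omega)$ for the sections of the twisted sheaf $\msh_{\Nilp}$ over $\Omega$.

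\subsubsection{The contraction principle.}\label{contr}
Suppose that the monoid $[0,1]$ acts on a stack $V$, with $0$ acting as a retraction to $V_0\to V$. Let $\cH$ be a sheaf of complexes, spaces or categories which is constant along $(0,1]$-orbits. Then $\Gamma(V,\cH)\cong\Gamma(V_0,\cH|_{V_0})$. The inverse is obtained by propagating sections from $\{0\}\times V$ to $\{1\}\times V$ along the action map.

\subsection{Generically regular nilpotent Higgs fields.}\label{geom}

A point $(E,\varphi)\in\Nilp^{\reg}$ has a unique $B^-$-reduction for which $\varphi$ takes values in $\mathfrak n^-$. The zeros of the simple root components of $\varphi$ form a $\check\Lambda^+$-valued divisor $D(\varphi)$. Its support is the set where $\varphi$ is not regular, and the induced $T$-bundle is $E_D=\check\rho(\omega_X)(-D)$ with $D=D(\varphi)$.

The locus $\deg D(\varphi)=\lambda$ is a smooth locally closed Lagrangian $\Nilp^\lambda$, and these loci stratify $\Nilp^{\reg}$ \cite[\S2.5]{FR}. Let $X^\lambda$ be the space of $\check\Lambda^+$-valued divisors of degree $\lambda$. The map $\Nilp^\lambda\to X^\lambda$ has a section $D\mapsto p_D=(E_D,\varphi_D)$, where $\varphi_D$ has only simple root components. Conjugating by $\check\rho(s^{-1})$, one sees that the scaling $\varphi\mapsto s^{-1}\varphi$ extends to $s=0$ and contracts $\Nilp^\lambda$ to this section; compare \cite{Ta}.

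\begin{lm}\label{semi}
Let $D(\varphi)\in\Div^+_\ux$, and let $U=\bigsqcup U_x$ be a union of disks around the points of $\ux$. For every $\varphi'\in\Nilp$ near $\varphi$, the divisor $D(\varphi')$ is supported in $U$, and $\deg D(\varphi')|_{U_x}\le D(\varphi)_x$ for all $x$.
\end{lm}

\begin{proof}
Regularity on the compact set $X\setminus U$ is an open condition. Locally there are finitely many strata, so it suffices to treat a sequence $\varphi_n\to\varphi$ in one stratum with $D(\varphi_n)\to D_\infty$. Along a subsequence the $B^-$-reductions converge in Drinfeld's compactification. The saturation of the limit contains $\varphi$, so it is the reduction attached to $\varphi$. The defect is $D(\varphi)-D_\infty$, and defects are sums of positive coroots.
\end{proof}

Let $I$ be an ideal in $\check\Lambda^+$. By the lemma, the condition $\deg D(\varphi)\in I$ defines an open substack $\Nilp^I_U\subset\Nilp_U$. We use the same notation when $I$ is an ideal in $\Div^+_\ux$, $U$ is a union of disks around $\ux$, and the condition is imposed on the tuple of local degrees.

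\subsubsection{Charts.}\label{charts}
Let $Y\to\Bun_G$ be the chart near $E_D$ given by trivializations on a sufficiently thick point of $X$. It is a torsor for a jet group $G_n$. A $T$-trivialization of $E_D$ gives a point $y_D\in Y$ fixed by $\check\rho(\bG_m)\subset G_n$. We orient this action so that $H^1(X,\mathfrak n_{E_D})$ has positive weights. Then $p_D$ is the differential at $y_D$ of a function of weight one. We twist the action on $T^*Y$ by fiberwise scaling so that it fixes $p_D$.

Let $L\subset T^*Y$ be the preimage of $\Nilp$. It lies in the zero level of the moment map for $G_n$. Let $\widetilde V\subset L$ be the preimage of the stratum of $p_D$. By the Rees construction, a $\bG_m$-orbit which has a limit corresponds to a reduction to $B$ or to $B^-$. This gives two descriptions.
\begin{itemize}
\item The attractor of $y_D$ (positive weights) is an $N_n$-torsor over $\Bun_N^D$, the stack of $B$-bundles inducing $E_D$.
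\item Near $p_D$, the repeller $L^-\subset L$ (weights $\le0$) consists of the points of $\widetilde V$ whose trivialization respects the $B^-$-reduction.
\end{itemize}
In particular $L^-$ is a smooth chart of the stratum, and $N_n\times L^-\to\widetilde V$ is a local isomorphism.

\subsection{Whittaker sheaves.}\label{whit}

We use the global Kirillov model; see \cite{Ga} and \cite[\S2.1]{B1}. For a finite set $J$, let $\cQ_J\to X^J$ be Drinfeld's compactification of the $\check\rho(\omega_X)$-twisted $\Bun_N$, with poles allowed at the marked points. It comes with a map $\sfp:\cQ_J/\bG_m\to\Bun_G$.

Consider sheaves on $\cQ_J/\bG_m$ which are equivariant for the kernel of the non-degenerate character $\chi$ of $LN$. Here $LN$ acts at auxiliary points where the reduction is non-degenerate. The Whittaker category is the quotient by the $LN$-equivariant sheaves, and we realize it as their left orthogonal. The coefficient functor is then characterized by
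$$\Hom(W,\coeff(\cF))=\Hom(W,\sfp^!\cF).$$

Let $s\in X^J$ have underlying set $\ux$. The fiber of $\cQ_J$ over $s$ is stratified by the stacks $\Bun_N^D$, and only the strata with $D\in\Div^+_\ux$ carry Whittaker sheaves. On such a stratum an equivariant sheaf has the form $\psi_D^*\cK$, where $\psi_D:\Bun^D_N\to\bA^1$ is the Whittaker function and $\cK$ is a sheaf on $\bA^1/\bG_m$. Taking vanishing cycles of $\cK$ identifies the Whittaker category of the stratum with $\Vect$. We write $W_D^*,W_D^!\in\Vect$ for the $*$- and $!$-restrictions of $W$ from $\cQ_J$ to this stratum over $s$.

Let $\Delta_D,\nabla_D\in\Whit_\ux$ be the $!$- and $*$-extensions of the generator. They are compact, and the $\Delta_D$ generate. For an ideal $I$ of either kind, let $\cQ^I$ be the closure of the corresponding strata, and let $\Whit^I$ be the category of Whittaker sheaves supported on it. Then $\Whit=\lim_I\Whit^I$ under $!$-restriction.

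\subsubsection{Fusion.}\label{fusion}
Let $\gamma:[0,1)\hookrightarrow X^J$ be a subanalytic arc with $\gamma(0)=\uy$, whose remaining points lie in one diagonal stratum and include $\ux$. Transport $W\in\Whit_\ux$ along the open arc, and let $W_\gamma$ be the $*$-extension over $\gamma(0)$. Its $*$-fiber at $\gamma(0)$ is the nearby cycle sheaf $\fus_\gamma(W)$. The functor $\fus_\gamma$ preserves compact objects, and preserves $\Whit^I$ for $I\subset\check\Lambda^+$.

Let $M$ be a weakly constructible Whittaker sheaf, with $!$-fibers $M_\ux$. We call $M$ \emph{horizontal} if its $!$-restrictions to the diagonal strata are locally constant families, and the boundary maps
\begin{equation}\label{horiz}
\Hom(W,M_\ux)\to\Hom(\fus_\gamma(W),M_\uy)
\end{equation}
are isomorphisms for all $\gamma$ and all compact $W$. In other words, $M_\ux\cong\fus_\gamma^R(M_\uy)$.

\subsubsection{The fundamental local equivalence.}\label{fle}
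The FLE \cite[\S6.2]{B1} identifies, locally over $\Ran(X)$, Whittaker sheaves constructible along the diagonal strata with lax sections of the constructible cosheaf defined by $\Rep_q(\check G)$. The functors $\fus_\gamma$ correspond to the specialization functors. Under this identification the factorization homology is the full subcategory of horizontal objects, and $\bL_\kappa$ is $\coeff$; see \cite[\S1.3, \S5.4, \S6.3]{B1}. We use the FLE only in \S\ref{final}.

\section{Microsheaves near a hyperbolic fixed point.}\label{local}

In this section $Y=Y^+\times Y^-\times\bR$, with coordinates $(y,t)$ and $y=(y^+,y^-)$. The group $\bR_{>0}$ acts linearly, with weight $1$ on $t$ and integer weights $w_i$ on the $y_i$. We assume $w_i\ge1$ on $Y^+$ and $w_i\le0$ on $Y^-$. Put $v=\sum w_iy_i\partial_i$ and $p=(0;dt)$. The Hamiltonian of the action is
$$h(y,t;\eta,\tau)=\tau t+\langle\eta,v\rangle.$$

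We call a sheaf $\cH$ \emph{balanced} if $h$ vanishes on $\SSup(\cH)$ near $p$. Monodromic sheaves, that is, sheaves locally constant along orbits, are balanced. A sheaf representing a germ of a microsheaf on $\Nilp$ is balanced but need not be monodromic, so hyperbolic localization does not apply to it directly.

\subsection{Two Morse groups.}

For a function $g(y)$ put $h(g)=g-vg$. This is the value of $h$ on the covector $dt-dg$ along the graph of $g$. If $g(0)=0$, put
$$m_g(\cH)=(\Gamma_{\{t\ge g\}}\cH)_0.$$

\begin{lm}\label{lens}
Let $\cH$ be balanced and $\epsilon>0$ small enough. Let $g_1\le g_2$ be Lipschitz functions on an open subset of $\{|y|<\epsilon\}$, equal outside a compact set. Suppose that $|g_i|,|dg_i|<\epsilon$ and $h(g_i)\le0$ almost everywhere. Then $\Hom(k_{\{g_1\le t<g_2\}},\cH)=0$.
\end{lm}

\begin{proof}
Put $\cK_a=k_{\{g_1-a\le t<g_2-a\}}$. Up to scaling, the nonzero covectors in $\SSup(\cK_0)$ are convex combinations of limits of the covectors $dt-dg_i$. So they are close to $p$ and satisfy $h\le0$. Translating down by $a$ lowers $h$ by $a\tau$. Hence for $0<a\le3\epsilon$ the sets $\SSup(\cK_a)$ and $\SSup(\cH)$ meet only in the zero section. By non-characteristic deformation, the continuation maps $\cK_a\to\cK_{a'}$, $a>a'>0$, induce isomorphisms on $\Hom(-,\cH)$. Since $\cK_0=\on{colim}_{a\to0}\cK_a$, the same holds for $\cK_{3\epsilon}\to\cK_0$. But the supports of these two sheaves are disjoint, so this map is zero.
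\end{proof}

Call an analytic function $g$ with $g(0)=0$ and $dg(0)=0$ \emph{negative}, resp.\ \emph{positive}, if the Hessian of $h(g)$ at $0$ is negative, resp.\ positive, definite. Both classes are convex. For example, $|y^+|^2-\theta|y^-|^2$ is negative for every $\theta>0$.

\begin{lm}\label{neg}
If $\cH$ is balanced and $g$ is negative, then $m_g(\cH)\cong(\Gamma_{Y^-}\Phi_t\cH)_0$.
\end{lm}

\begin{proof}
For $g\le g'$ there is a map $m_{g'}(\cH)\to m_g(\cH)$. Suppose that for all small $\delta$ we have a function $g\le g_\delta\le g'$ which equals $g'$ near $0$, equals $g$ for $|y|\ge2\delta$, and is such that Lemma \ref{lens} applies to $(g,g_\delta)$. The sets $\{g\le t<g_\delta\}$ are then cofinal among the traces of neighborhoods of $0$ on $\{g\le t<g'\}$, so the map is an isomorphism.

We use this three times. Let $b(r)$ be a smooth non-increasing function, equal to $1$ for $r\le\delta/2$ and to $0$ for $r\ge\delta$, with $|b'|\le4/\delta$. In each case $g_\delta$ and $dg_\delta$ are $O(\delta)$ on the relevant ball, so only the sign of $h(g_\delta)$ needs checking.

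\emph{Step 1.} Let $g$ be negative, and suppose that $0\le g'-g\le\theta|y|^2$ and $|d(g'-g)|\le\theta|y|$. Take $g_\delta=g+b(|y|)(g'-g)$. Then $h(g_\delta)=h(g)+O(\theta|y|^2)$, which is $\le0$ for small $\theta$, uniformly in $\delta$. Any two negative functions are joined by a segment of negative functions, hence by a zigzag of such comparisons. So $m_g(\cH)$ does not depend on the negative function $g$.

\emph{Step 2.} Let $g=|y^+|^2-\theta|y^-|^2$ and $g'=|y^+|^2$. Take $g_\delta=g+\beta(g'-g)$ with $\beta=b(|y^+|)b(|y^-|)$. Then
$$h(g_\delta)=(1-\beta)h(g)+\beta h(g')-\theta|y^-|^2v\beta\le-|y^+|^2-\theta|y^-|^2v\beta.$$
We have $v(b(|y^-|))\ge0$. So $v\beta$, which is bounded uniformly in $\delta$, can be negative only where $|y^-|\le\delta\le2|y^+|$. Thus $h(g_\delta)\le0$ for small $\theta$.

\emph{Step 3.} Let $g'=|y^+|^2$ and $g=u(|y^+|)$, where $u$ is convex, of class $C^1$, and $0<u(r)\le r^2$ for $r>0$. Put
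$$c=u(\delta)/\delta,\qquad g''=\max\big(g,\min(g',c|y^+|)\big),\qquad g_\delta=g+b(|y^-|)(g''-g).$$
By convexity $g''=g$ for $|y^+|\ge\delta$. Since $v|y^+|\ge|y^+|$, each of $g$, $g'$ and $c|y^+|$ has $h\le0$. Hence so does $g''$, and
$$h(g_\delta)=(1-b)h(g)+b\,h(g'')-(g''-g)\,v(b(|y^-|))\le0.$$

So the group in Step 1 is isomorphic to $\on{colim}_u m_{u(|y^+|)}(\cH)$, the colimit being taken as $u$ decreases. Near the origin, the sets $\{0\le t<u(|y^+|)\}$ are cofinal among neighborhoods of $\{t=0\}\setminus Y^-$ in $\{t\ge0\}$. Therefore this colimit is $(\Gamma_{Y^-}\Phi_t\cH)_0$.
\end{proof}

From now on sheaves are weakly constructible. If $g$ is positive or negative, then $h(g)\ne0$ for small $y\neq 0$, so $\Phi_{t-g}\cH$ is locally supported at the origin. It follows that
\begin{equation}\label{dual}
m_g(\cH)^\vee\cong m_{-g}(\bD\cH),
\end{equation}
where the right-hand side is formed with the coordinate $-t$. In particular Step 1 dualizes, and $m_g(\cH)$ is also independent of the choice of a positive $g$.

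\begin{df}
Put $m^+(\cH)=m_g(\cH)$ for $g$ positive, and $m^-(\cH)=m_g(\cH)$ for $g$ negative.
\end{df}

These functors depend only on the germ of $\cH$ in $\msh$ at $p$.

\begin{rem}\label{simple}
Along a smooth Legendrian through $p$, the function $h$ vanishes to second order, and its Hessian depends only on the tangent space. So the Legendrian defined by a positive or negative $g$ is transverse to any smooth Legendrian contained in $\{h=0\}$. By (M2), each of $m^\pm$ identifies germs of microsheaves on the latter with $\Vect$.
\end{rem}

The next lemma is a variant of the main argument of \cite{NT}. Put $\cT=k_{\{y^-=0,\,t\ge0\}}$. Morphisms out of $\cT$ are taken over a small product of balls in $Y^+\times\bR$ and $Y^-$.

\begin{lm}\label{NT}
If $\cH$ is monodromic, then $m^+(\cH)\cong\Hom(\cT,\cH)$.
\end{lm}

\begin{proof}
The group $m^+(\cH)$ is $\Hom(k_R,\cH)$, where
$$R=\{t\ge|y^-|^2-|y^+|^2,\ |(y^+,t)|<\epsilon\}.$$
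Let $R_0\subset R$ be the closed subset $\{y^-=0,\ t\ge0\}$. An orbit meeting $R\setminus R_0$ enters it transversally through the closed face and leaves it through the open face, both at finite times. So $R\setminus R_0$ is fibered in half-open orbit segments, and $\Hom(k_{R\setminus R_0},\cH)=0$.
\end{proof}

\subsection{The hyperbolic stalk of \texorpdfstring{$\mhom$}{mu-hom}.}

The slice $\{\tau=1\}\subset T^*Y$ carries the linear action for which $\eta_i$ has weight $1-w_i$. For a sheaf $\cM$ on the slice put $\hyp(\cM)=(\Gamma_{Z^-}\cM)_p$, where $Z^-$ is the subspace of weights $\le0$. Let $q_1,q_2$ denote the projections from a product.

\begin{pr}\label{key}
For balanced $\cF$ and $\cG$ we have
$$\hyp(\mhom(\cF,\cG))\approx\Hom(m^+\cF,m^-\cG).$$
If $\cF$ is constructible, we also have $\hyp(\bD\mhom(\cF,\cG))\approx\Hom(m^+\cG,m^-\cF)$.
\end{pr}

\begin{proof}
Put $\cH=\sHom(q_1^*\cF,q_2^!\cG)$. We first record a Thom--Sebastiani formula. For any weakly constructible $\cF,\cG$ and analytic functions $f_1,f_2$ vanishing at the origins,
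\begin{equation}\label{TS}
(\Phi_{f_2-f_1}\cH)_0\cong\Hom\big(i_0^!\Phi_{f_1}\cF,(\Phi_{f_2}\cG)_0\big).
\end{equation}
Indeed, restrict to a product $B_1\times B_2$ of small open balls and push forward along $f_1\times f_2$. This replaces $\cF$ by $f_{1!}(\cF|_{B_1})$ and $\cG$ by $f_{2*}(\cG|_{B_2})$. These are weakly constructible sheaves on $\bR$, and their vanishing cycles at $0$ are the two arguments on the right of \eqref{TS}. On $\bR$ the formula is (M2). Taking one factor constant in \eqref{TS}, we also see that $m^\pm$ change only by a shift under pullback along an equivariant submersion.

Now consider $Y\times Y\times(Y^+\times Y^-)^*$, with coordinates $(y_1,t_1,y_2,t_2,\eta)$, and the function
$$f=t_2-t_1+\langle\eta,y_2-y_1\rangle.$$
The sheaf $\Phi_f(\cH\boxtimes k)$ is supported on $\{y_1=y_2,\ t_1=t_2\}$, which is the slice $\{\tau=1\}$. There it coincides with $\mhom(\cF,\cG)$. This restates \cite[Theorem 4.3.2]{KS}: over a convex set of values of $\eta$, sections supported in $\{f\ge0\}$ are sections of $\cH$ supported in the polar cone.

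The function $f$ has weight one, and $\cH\boxtimes k$ is balanced at $df$. Apply Lemma \ref{neg} with $f$ as the last coordinate. It shows that $\hyp(\mhom(\cF,\cG))$ is the stalk of $\Phi_{f-g}(\cH\boxtimes k)$, for any negative function $g$ of $(y_1,t_1,y_2,\eta)$. The form $\langle\eta,y_2-y_1\rangle$ is killed by $h$, so we may add it to $g$. Hence we may take $f-g=f_2-f_1$, where
$$f_1=t_1+t_1^2+g_0(y_1),\qquad f_2=t_2-g_0(y_2)-g_0(\eta),$$
and $g_0$ denotes $|{\cdot}^+|^2-|{\cdot}^-|^2$ on each factor. The zero set of $f_1$ is the graph of a positive function, and that of $f_2$ is the graph of a negative one. The first claim now follows from \eqref{TS}.

If $\cF$ is constructible, then $\cH=\bD\cF\boxtimes\cG$, so $\bD\cH=\sHom(q_2^*\cG,q_1^!\cF)$. Since $\bD\Phi_f\cong\Phi_{-f}\bD$, we get $\bD\mhom(\cF,\cG)\approx\mhom(\cG,\cF)$. This gives the second claim.
\end{proof}

\begin{cor}\label{compare}
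If $\cH$ is monodromic, the natural map $\Hom(\cT,\cH)\to\mhom(\cT,\cH)_p$ is an isomorphism.
\end{cor}

\begin{proof}
This is clear for $\cH=\cT\otimes C$ with $C\in\Vect$. Passing to the cone of $\cT\otimes\Hom(\cT,\cH)\to\cH$, we may assume that $\Hom(\cT,\cH)=0$. Then $m^+\cH=0$ by Lemma \ref{NT}. The set $\SSup(\cT)$ meets $Z^-$ only at $p$. So the dual of $\mhom(\cT,\cH)_p$ is $\hyp(\bD\mhom(\cT,\cH))$, which vanishes by Proposition \ref{key}.
\end{proof}

\subsection{Extension across a cotangent fiber.}

\begin{pr}\label{ext}
Suppose that $Y^-=0$. Let $L\subset\{h=0\}$ be the germ at $p$ of an invariant subanalytic conic Lagrangian containing $V=T_0^*Y$. Every microsheaf on $L\setminus V$ extends to a microsheaf on $L$ near $p$.
\end{pr}

\begin{proof}
On $\{h=0,\tau=1\}$ the coordinate $t$ is determined by $(y,\eta)$, and $V$ is the locus $y=0$. Let $\Sigma=\{|y|=r\}$ for small $r$, and let
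$$\pi:(Y^+\setminus0)\times\bR\to\Sigma\times\bR$$
be the quotient by $\bR_{>0}$. The forward flow carries each point with $0<|y|\le r$ to a point over $\Sigma$, and it does not increase $|\eta|$. So by (M1), for $0<|y|\le r$ and small $\eta$, our microsheaf is the pullback of a microsheaf $\cF_\Sigma$. The latter is defined near the compact Legendrian $Z=\{t=0,\eta=0\}$ in the cosphere bundle of $\Sigma\times\bR$, and is supported on the Legendrian $\Lambda$ induced by $L$.

By (M4) for $Z\subset\Lambda\cup Z$, there is a sheaf $\cG$ on $\Sigma\times\bR$ which agrees with $\cF_\Sigma$ on a neighborhood $\Omega$ of $Z$. Let $\cF$ be the extension by zero of $\pi^*\cG$ to $Y$. It is monodromic, so $\SSup(\cF)\subset\{h=0\}$. A point of $\{h=0\}$ close to $p$ either lies in $V$ or flows forward into $\Omega$. Hence near $p$ the sheaf $\cF$ is microsupported on $L$, and it agrees with the given microsheaf off $V$.
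\end{proof}

\section{Attaching a stratum of the nilpotent cone.}\label{attach}

\subsection{The recollement.}

Fix $\ux$. For an ideal $I\subset\Div^+_\ux$ put
$$\cA^I_\ux=\underset{U}{\on{colim}}\ \msh_\kappa(\Nilp^I_U).$$
Here $U$ runs over shrinking unions of disks around $\ux$, and the colimit is taken in large $\infty$-categories. For $D\in I$, the chart of \S\ref{charts} puts us in the setting of Section \ref{local} at $p_D$: we linearize the action, and let $t$ be the real part of a weight one coordinate with differential $p_D$. We obtain functors $m^\pm_D:\cA^I_\ux\to\Vect$.

Let $D$ be maximal in $I$. Put $I'=I\setminus\{D\}$, and let $j^*:\cA^I_\ux\to\cA^{I'}_\ux$ be the restriction.

\begin{pr}\label{recoll}
\begin{enumerate}[(a)]
\item The kernel of $j^*$ is equivalent to $\Vect$ via either of $m_D^\pm$. Let $\cS$ be an object of rank one in it.
\item The fiber of $\Hom(\cF,\cG)\to\Hom(j^*\cF,j^*\cG)$ is $\approx\Hom(m^+_D\cF,m^-_D\cG)$.
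\item Every $\cF$ fits into triangles $\cF'\to\cF\to\cS\otimes C'$ and $\cS\otimes C''\to\cF\to\cF''$, with $m^+_D\cF'=0$ and $m^-_D\cF''=0$.
\item The functor $j^*$ is essentially surjective.
\end{enumerate}
\end{pr}

\begin{proof}
Let $V_U=\Nilp^I_U\setminus\Nilp^{I'}_U$. This is a smooth Lagrangian, closed in $\Nilp^I_U$. It contracts to a product of symmetric powers of disks, and these products form a basis of neighborhoods of $D$ in the space of divisors. By \S\ref{contr}, for any conic sheaf on $V_U$, the colimit over $U$ of its sections is its stalk at $p_D$.

For (a), apply this to the sheaf of microsheaves supported on $V_U$, and use Remark \ref{simple}.

For (b), apply it to the $!$-restriction of $\mhom(\cF,\cG)$ to $V_U$. Since $L^-$ is a smooth chart of $V_U$, the stalk is $\hyp(\mhom(\cF,\cG))$ up to a shift. Now use Proposition \ref{key}.

By (a) and (b), $\Hom(\cF,\cS\otimes C)\approx\Hom(m_D^+\cF,C)$ and $\Hom(\cS,\cF)\approx m_D^-\cF$. So the inclusion of $\ker j^*$ has both adjoints, and the unit and counit give (c).

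For (d), apply the same principle to the sheaf of spaces on $V_U$ formed by the extensions of a given microsheaf. It suffices to construct an extension near $p_D$ in the chart $T^*Y$. We reduce this to Proposition \ref{ext}.

The group $N_n$ acts locally freely at $p_D$. The directions of its orbit have positive weights, while the radial direction has weight zero. So the zero level $C$ of its moment map is a $\bG_m$-stable regular involutive submanifold of the complex contact manifold $\mathbb PT^*Y$. The Darboux theorem for such a pair holds equivariantly, by averaging Moser's argument over the unit circle. We get homogeneous contact coordinates $(t,x_i,\xi_i)$ in which $C=\{x_1=\dots=x_a=0\}$. Here $t$ has weight one, and the weights of $x_i$ and $\xi_i$ add up to one. The $N_n$-orbits in $C$ run in the directions $\xi_1,\dots,\xi_a$. After a partial Legendre transformation, $x_i$ has weight $\ge1$ for $i>a$.

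The set $L$ lies in $C$ and is a union of $N_n$-orbits. So it remains invariant if we change the weights of $x_1,\dots,x_a$ to $1$ and those of $\xi_1,\dots,\xi_a$ to $0$. Moreover $\widetilde V=N_n\cdot L^-$ is contained in $\{x=0,t=0\}$, and equals it by dimension. Thus, after a contact transformation, $\widetilde V$ is a cotangent fiber, and $L$ is invariant under a linear action with positive weights. The Hamiltonian of this action vanishes on $L$, because $L$ is a conic Lagrangian. Proposition \ref{ext} now applies.
\end{proof}

\section{Whittaker coefficients of microsheaves.}\label{coeffs}

Fix an open $U\subset X$, an ideal $I\subset\check\Lambda^+$, and $\cF\in\msh_\kappa(\Nilp^I_U)$. Everything that concerns a single fiber applies equally to an ideal in $\Div^+_\ux$.

\subsection{The pairing with a Whittaker sheaf.}

Let $W$ be a constructible Whittaker sheaf on $\cQ^I_J$ over $U^J$. We use the sheaf $\mhom(W\to\cF)$ of \cite[\S4.4]{KS}, attached to the map $\sfp$. It lives on $(\cQ^I_J/\bG_m)\times_{\Bun_G}\Nilp^I_U$. It is defined by microlocalization along the graph of $\sfp$, which only requires the target to be smooth. It is compatible with smooth covers and closed embeddings of the source.

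Concretely, over a quasi-compact open of $\Bun_G$, the Pl\"ucker maps embed $\cQ^I_J$ equivariantly into a vector bundle $P$ over $\Bun_G\times X^J$. There the sheaf is $\mhom(W,\sfp^!\cF)$, computed on $T^*P$. In particular it makes sense, functorially, for a microsheaf $\cF$.

A point $b\in\cQ_J$ gives a twisted $N$-reduction at the generic point of $X$. So the condition $\varphi\in\tau\varphi_0+\mathfrak b$, with $\tau\in\bC$, makes sense there; here $\varphi_0$ is $\varphi_D$ for $D=0$.

\begin{lm}\label{spr}
The sheaf $\mhom(W\to\cF)$ is supported on pairs $(b,\varphi)$ with $\varphi\in\tau\varphi_0+\mathfrak b$ for some $\tau$. The locus of all pairs with $b\in\cQ^I_J$, $\varphi$ nilpotent and $\tau\ne0$, taken modulo $\bG_m$, is a variety $\Spr$ which is proper over $X^J$. Over $U^J$ it maps to $\Nilp^I_U$.
\end{lm}

\begin{proof}
At a point of the support, the pullback of $\varphi$ lies in $\SSup(W)$. So it annihilates the vector fields coming from the Lie algebra of $\ker\chi$ at an auxiliary point, since $W$ is constant along them. By the residue pairing, this says $\varphi\in\tau\varphi_0+\mathfrak b$.

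Use $\bG_m$ to normalize $\tau=1$. By Kostant's theorem, $N$ acts simply transitively on the nilpotent elements of $\varphi_0+\mathfrak b$. So wherever $b$ is non-degenerate, $(E,b,\varphi)$ is uniquely isomorphic to $(E_0,\varphi_0)$ with its standard reduction, and this holds in families. Thus $E$ is a modification of $E_0$ on which $\varphi_0$ has no poles.

Let $S_\nu$ and $S^-_\mu$ be the orbits of $LN$ and $LN^-$ on the affine Grassmannian. At a point $z\in X$ the modification lies in $S_\nu\cap S_\mu^-$. Here $\nu$ is the value at $z$ of the divisor of $b$, and $\mu=D(\varphi)_z$ is dominant. The intersection is of finite type, it is empty unless $\mu\le\nu$, and it is a point if $\mu=\nu$. Away from the marked points $\nu\le0$, so $\mu=\nu=0$ and the modification is trivial. At the marked points, $I$ bounds $\nu$ from above, which leaves finitely many pairs $(\mu,\nu)$. Hence $\Spr$ is a closed subvariety of finite type in the Beilinson--Drinfeld Grassmannian. The inequalities $\mu\le\nu$ give the last claim.
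\end{proof}

Let $\cM$ be the restriction of $\mhom(W\to\cF)$ to $\Spr$, and let $\pi:\Spr\to X^J$ be the projection. Put
$$\cE(W)=\pi_*\cM,\qquad c(\cF)(W)=\Gamma(U^J,\cE(W)).$$
The sheaf $\cE(W)$ is weakly constructible, by (M3) and the properness of $\pi$.

\subsection{Two filtrations.}

\begin{pr}\label{filt}
Let $s\in U^J$ have underlying set $\ux$.
\begin{enumerate}[(a)]
\item The stalk $i_s^*\cE(W)$ has a finite filtration, indexed by $D\in\Div^+_\ux$ with $\deg D\in I$, whose pieces are $\approx\Hom(W^!_D,m^-_D\cF)$.
\item The dual of the costalk $i_s^!\cE(W)$ has such a filtration with pieces $\approx\Hom(m^+_D\cF,W^*_D)$.
\end{enumerate}
\end{pr}

\begin{proof}
Scaling the Higgs field acts on $\Spr$ through $\check\rho$, and $\cM$ is monodromic. The fixed points over $s$ are the points $t^D$ of the Grassmannian with $D$ dominant. The point $t^D$ lies over $p_D$.

Over a small neighborhood of $s$, stratify $\Spr$ by the local degrees of $D(\varphi)$ near $\ux$. The strata are the intersections with the families of $LN^-$-orbits, that is, the repellers. Each contracts to its fixed locus, which is finite over the base and has the single point $t^D$ over $s$. By \S\ref{contr}, $i_s^*\pi_*\cM$ is filtered by the stalks at $t^D$ of the $!$-restrictions of $\cM$ to the repellers. The same holds for $\bD\cM$. Since $\pi$ is proper, $i_s^*\pi_*\bD\cM$ is dual to $i_s^!\pi_*\cM$.

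These stalks change only by a shift under smooth equivariant covers. So we may compute them on the manifold $P\times_{\Bun_G}Y$, where $Y$ is the chart of \S\ref{charts}. We let $\bG_m$ act both on the trivialization and on the Pl\"ucker maps, so as to fix the split reduction of $E_D$. There $W$ is monodromic and $\sfp^!\cF$ is balanced. By Proposition \ref{key}, the pieces are $\Hom(m^+W,m_D^-\cF)$ and $\Hom(m_D^+\cF,m^-W)$ respectively.

It remains to compute $m^\pm W$. The attractor of the fixed point lies over $s$. It meets the preimage of $\cQ^I_J$ in the $N_n$-torsor over $\Bun_N^D$ from \S\ref{charts}, since the Pl\"ucker maps have a limit only if they take values in the highest weight lines. On this torsor $t$ and $\on{Re}\psi_D$ agree: both have weight one, they have the same differential, and all weights are positive. So Lemma \ref{NT} gives $m^+W\approx W^!_D$. By \eqref{dual}, $m^-W\approx W_D^*$.
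\end{proof}

\subsection{Moving the points.}

In \cite{B1}, compatibility with collisions is deduced from a pairing which commutes with both $*$- and $!$-operations. Here the two filtrations play that role.

\begin{pr}\label{horizontal}
The functional $c(\cF)$ is represented by a horizontal object of $\Whit^I$ over $U^J$. This object is functorial in $\cF$, and compatible with $!$-restriction to diagonals and with shrinking $U$ and $I$.
\end{pr}

\begin{proof}
For a locally closed subanalytic $Z\subset U^J$, let $W_Z$ be the extension by zero of the restriction of $W$ over $Z$. If $Z$ is open, Proposition \ref{filt}(b) shows that $\cE(W_Z)$ has zero costalks outside $Z$. Hence
\begin{equation}\label{linear}
\cE(W_Z)\cong\Gamma_Z\,\cE(W),
\end{equation}
first for open $Z$, and then for locally closed $Z$ by taking cones.

Next, let $W_\gamma$ be as in \S\ref{fusion}, with $W$ compact. Its $!$-fiber at $\gamma(0)$ is zero. So Proposition \ref{filt}(a) gives
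\begin{equation}\label{arc}
i^*_{\gamma(0)}\cE(W_\gamma)=0.
\end{equation}

Let $\Delta$ be a locally constant family of standard objects over an open part of a diagonal stratum. For an arc $\gamma$ inside this part, \eqref{linear} and \eqref{arc} say that the generization map of $\bD\cE(\Delta)$ along $\gamma$ is an isomorphism. Since $\cE(\Delta)$ is weakly constructible, it is locally constant there.

Let $\cW^c$ be the category of constructible objects of $\Whit^I$ whose support has compact image in $U^J$. Weakly constructible objects embed fully faithfully into exact functors $(\cW^c)^{\on{op}}\to\Vect$. Indeed, each of them is a filtered colimit of objects of $\cW^c$ adapted to one triangulation, and $\Hom(W,-)$ commutes with such colimits for $W\in\cW^c$. The image is stable under cones and under $*$-extension from strata. So it suffices to check representability after $!$-restriction to each of the finitely many relevant strata of $\cQ^I_J$. By \eqref{linear}, that restriction is $Z\mapsto\Gamma(Z,\cE(\Delta))$, which we have seen is a locally constant sheaf.

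Thus $c(\cF)$ is represented by an object $M$ which is locally constant along strata, and $\cE(W)$ is the sheaf on $U^J$ of morphisms from $W$ to $M$. Now \eqref{arc} says exactly that \eqref{horiz} is an isomorphism. The compatibilities hold by construction.
\end{proof}

We denote the resulting object over $\Ran(U)$ again by $c(\cF)$, and its $!$-fibers by $c_\ux(\cF)$.

\subsection{Comparison with the coefficient functor.}

\begin{pr}\label{honest}
For $\cF\in\Shv_{\kappa,\Nilp}(\Bun_G)$ there is a natural isomorphism $\coeff(\cF)\cong c(\res\cF)$ in $\Whit^I$, compatibly in $I$ and $J$.
\end{pr}

\begin{proof}
The complex $\Hom(W,\sfp^!\cF)$ is the complex of global sections of $\mhom(W\to\cF)$. Restriction to $\{\tau\ne0\}$ defines a map $\coeff(\cF)\to c(\res\cF)$. Both sides are weakly constructible, so it suffices to test the map on $W=\Delta_D$, supported over one point $s$.

For this $W$ only the piece indexed by $D$ survives in Proposition \ref{filt}(b). The repeller of $t^D$ meets the support of $\cM$ in $t^D$ alone. So $c(\res\cF)(\Delta_D)\to\cM_{t^D}$ is an isomorphism, and we must show that
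\begin{equation}\label{tostalk}
\Hom(\Delta_D,\sfp^!\cF)\to\cM_{t^D}
\end{equation}
is one. Both sides involve only the open stratum $\Bun_N^D$ of the support. Since $N_n$ is unipotent, we may pull back to the attractor of $y_D$ in the chart $Y$.

There $\Delta_D$ is, up to a shift, $\psi_D^*u_*k$, where $u:\bG_m\hookrightarrow\bA^1$. There is a map $k_{\{\on{Re}\ge0\}}[-1]\to u_*k$ which is a microlocal isomorphism at the covector $1$ over the origin. It identifies equivariant morphisms out of $u_*k$ with ordinary morphisms out of $k_{\{\on{Re}\ge0\}}[-1]$, as both compute vanishing cycles. This turns \eqref{tostalk} into the map $\Hom(\cT,\cF)\to\mhom(\cT,\cF)_{p_D}$, which is an isomorphism by Corollary \ref{compare}.
\end{proof}

\section{The equivalence.}

\subsection{Small disks.}

\begin{thm}\label{disks}
For every $\ux$ and every ideal $I\subset\Div^+_\ux$, the functor $c_\ux:\cA^I_\ux\to\Whit^I_\ux$ is an equivalence.
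\end{thm}

\begin{proof}
We use induction on $|I|$, the empty case being trivial. Keep the notation of Section \ref{attach}, and write $c$ for $c_\ux$. Let $r:\Whit^I_\ux\to\Whit^{I'}_\ux$ be the $!$-restriction. It is right adjoint to the inclusion, its kernel is $\nabla_D\otimes\Vect$, and $rc\cong cj^*$. An object $M$ lies in $\Whit^{I'}_\ux$ if and only if $\Hom(\Delta_D,M)=0$. Proposition \ref{filt}, applied to $\Delta_D$ and $\nabla_D$, gives
\begin{equation}\label{two}
\Hom(\Delta_D,c\cF)^\vee\approx(m_D^+\cF)^\vee,\qquad\Hom(\nabla_D,c\cF)\approx m^-_D\cF.
\end{equation}
By the second formula and Proposition \ref{recoll}(a), $c$ restricts to an equivalence $\ker j^*\to\ker r$.

We show that $\Hom(\cF,\cG)\to\Hom(c\cF,c\cG)$ is an isomorphism. By Proposition \ref{recoll}(c), there are three cases to consider.
\begin{itemize}
\item If $m^+_D\cF=0$, then $c\cF\in\Whit^{I'}_\ux$ by \eqref{two}. So the target is $\Hom(cj^*\cF,cj^*\cG)$. The source is $\Hom(j^*\cF,j^*\cG)$ by Proposition \ref{recoll}(b). These agree by induction.
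\item If $\cF\in\ker j^*$ and $m^-_D\cG=0$, both sides vanish, by Proposition \ref{recoll}(b) and \eqref{two}.
\item If $\cF,\cG\in\ker j^*$, the claim was proved above.
\end{itemize}

The essential image of $c$ is therefore stable under cones, and it contains $\ker r$. Let $M\in\Whit^{I'}_\ux$. By induction and Proposition \ref{recoll}(d), $M\cong cj^*\cF$ for some $\cF$. By Proposition \ref{recoll}(c) we may assume $m^+_D\cF=0$, and then $c\cF\cong M$. Every object of $\Whit^I_\ux$ is an extension of an object of $\ker r$ by such an $M$, so $c$ is essentially surjective.
\end{proof}

\subsection{Descent over the Ran space.}

For a nonempty finite disjoint union of disks $U$, let $\Ran\langle U\rangle$ be the set of finite subsets of $U$ meeting every component. These sets form a basis of the topology of $\Ran(X)$. Fix an ideal $I\subset\check\Lambda^+$. For an open $O\subset\Ran(X)$ put
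$$\cA^I(O)=\lim_{\Ran\langle U\rangle\subset O}\msh_\kappa(\Nilp^I_U).$$

\begin{lm}\label{descent}
The presheaf $\cA^I$ is a hypersheaf, with stalks $\cA^I_\ux$. For every nonempty connected open $U\subset X$ we have $\cA^I(\Ran(U))\cong\msh_\kappa(\Nilp^I_U)$.
\end{lm}

\begin{proof}
Consider the sheaf of spaces $\mathcal N(O)=\on{colim}_{\Ran\langle U\rangle\subset O}\Nilp^I_U$ on the charts of $\Nilp^I_X$. Then $\cA^I(O)$ is the category of maps from $\mathcal N(O)$ to $\msh_{\Nilp}$. The charts are finite-dimensional, so statements about $\mathcal N(O)$ can be checked on stalks.

Take a point $\varphi$, and let $\Ran_\varphi\subset\Ran(X)$ consist of the sets containing the support of $D(\varphi)$. The intersection $\Ran\langle U\rangle\cap\Ran_\varphi$ is weakly contractible if $\varphi\in\Nilp_U$ \cite[\S5.5.1]{HA}, and empty otherwise. By \cite[Theorem A.3.1]{HA}, the stalk of $\mathcal N(O)$ at $\varphi$ is thus the weak homotopy type of $O\cap\Ran_\varphi$. This takes hypercovers to colimit diagrams \cite{DI}, so $\cA^I$ is a hypersheaf. For $O=\Ran(U)$ with $U$ connected, the stalk is contractible if $\varphi\in\Nilp_U$ and empty otherwise. So $\mathcal N(O)=\Nilp^I_U$ in that case. The description of the stalks of $\cA^I$ is clear from the definition.
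\end{proof}

\subsection{Proofs of the main theorems.}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
By the FLE, the categories $\Whit_\ux$ and the functors $\fus_\gamma$ form a constructible cosheaf. The subcategories $\Whit^I_\ux$ form a subcosheaf. Let $\cZ^I(O)$ be the category of horizontal objects of $\Whit^I$ over $O$. It is the limit of the categories $\Whit^I_\ux$ along the right adjoints of the specialization functors. So $\cZ^I$ is a hypersheaf with stalks $\Whit^I_\ux$, and
$$\lim_I\cZ^I(\Ran(U))=\int_U\Rep_q(\check G).$$

Proposition \ref{horizontal} gives a map of hypersheaves $c:\cA^I\to\cZ^I$. By Theorem \ref{disks} it is an equivalence on stalks, hence an equivalence. Evaluate it on $\Ran(U)$ using Lemma \ref{descent}, and pass to the limit over $I$. Since the opens $\Nilp^I_U$ exhaust $\Nilp_U$, we obtain the equivalence $\bL^\mu_\kappa$. The last assertion is Proposition \ref{honest}.
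\end{proof}

\begin{proof}[Proof of Theorem \ref{uncond}]
We first check that $\cA^I$ is locally constant on each stratum of $\Ran(X)$. The category $\Whit^I_\ux$ is generated by a finite exceptional collection of compact objects with finite-dimensional morphism complexes. Such a collection spans a finitely presented DG category, so by Theorem \ref{disks} it lifts to $\msh_\kappa(\Nilp^I_U)$ for small $U$. Extend the lift to a continuous functor $F$ on $\Whit^I_\ux$.

By Proposition \ref{filt}(a) the functor $c_\ux$ is continuous, so $c_\ux F\cong\on{Id}$. By Proposition \ref{horizontal}, $c_\uy F$ is then an equivalence for all nearby $\uy$ in the same stratum. By Theorem \ref{disks}, $F$ induces equivalences on the stalks at these points, so it trivializes $\cA^I$ on the stratum near $\ux$.

Hence $\cA^I$ is a constructible hypersheaf. By \cite{Lej} it is a functor on the exit path category, and its sections are the limits of this functor. Its values are the categories $\Whit^I_\ux$. Its transition functors are the right adjoints of the $\fus_\gamma$, by \eqref{horiz}. Taking the limit over $I$ and passing to left adjoints gives the required cosheaf. The remaining assertions are Lemma \ref{descent} and Proposition \ref{honest}.
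\end{proof}

\begin{thebibliography}{BDMN}

\bibitem[BDMN]{BDMN} G.~Bellamy, C.~Dodd, K.~McGerty, T.~Nevins, \emph{Categorical cell decomposition of quantized symplectic algebraic varieties}, Geom. Topol. 21 (2017).

\bibitem[BZN]{BZN} D.~Ben-Zvi, D.~Nadler, \emph{Betti geometric Langlands}, arXiv:1606.08523.

\bibitem[B1]{B1} E.~Bogdanova, \emph{Quantum Betti geometric Langlands functor}, arXiv:2606.29585.

\bibitem[B2]{B2} E.~Bogdanova, \emph{Non-vanishing of quantum geometric Whittaker coefficients}, arXiv:2508.19058.

\bibitem[Br]{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[DI]{DI} D.~Dugger, D.~Isaksen, \emph{Topological hypercovers and $\bA^1$-realizations}, Math. Z. 246 (2004).

\bibitem[FR]{FR} J.~F{\ae}rgeman, S.~Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

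\bibitem[Ga]{Ga} D.~Gaitsgory, \emph{The local and global versions of the Whittaker category}, arXiv:1811.02468.

\bibitem[GLC]{GLC} D.~Arinkin, D.~Beraldo, J.~Campbell, L.~Chen, J.~F{\ae}rgeman, D.~Gaitsgory, K.~Lin, S.~Raskin, N.~Rozenblyum, \emph{Proof of the geometric Langlands conjecture I--V}, preprints, 2024.

\bibitem[Gu]{Gu} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, arXiv:1905.07341.

\bibitem[HA]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KL]{KL} C.~Kuo, W.~Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

\bibitem[Lej]{Lej} D.~Lejay, \emph{Constructible hypersheaves via exit paths}, arXiv:2102.12325.

\bibitem[LNS]{LNS} W.~Li, D.~Nadler, V.~Shende, \emph{Microsheaf composition of Lagrangian correspondences}, arXiv:2511.19814.

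\bibitem[Na]{Na} D.~Nadler, \emph{Fukaya categories as categorical Morse homology}, SIGMA 10 (2014).

\bibitem[NS]{NS} D.~Nadler, V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem[NT]{NT} D.~Nadler, J.~Taylor, \emph{The Whittaker functional is a shifted microstalk}, arXiv:2206.09216.

\bibitem[OAI]{OAI} OpenAI, \emph{Global quantum geometric Langlands at irrational level}, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem[Pa]{Pa} J.~Park, \emph{Spectral action in Betti metaplectic Langlands}, arXiv:2611.19626.

\bibitem[RS]{RS} M.~Robalo, P.~Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. 54 (2018).

\bibitem[Tam]{Tam} D.~Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.

\bibitem[Ta]{Ta} J.~Taylor, \emph{The tilting property of Whittaker averaged central sheaves}, arXiv:2606.25387.

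\end{thebibliography}

\end{document}
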